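\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bs}{\backslash}
\newcommand{\wt}{\widetilde}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Res}{\operatorname*{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
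\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Cusp forms in large rank]{The bottom of the cuspidal spectrum of $\GL(n,\Z)$ for large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the everywhere unramified cuspidal representations of $\GL(n)$ over $\Q$ whose Archimedean parameters have root mean square at most $T$. If $T_0\le T\le n$, where $T_0$ is an absolute constant, the logarithm of their number is $\frac12n^2\log T+O(n^2)$. In particular, the first cuspidal eigenvalue of $\SL(n,\Z)$ is $(n^3-n)/24+O(n)$. This answers a question of S.~D.~Miller.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X_n=\SL(n,\R)/\SO(n)$. For fixed $n$, much is known about the large cuspidal eigenvalues of the arithmetic quotients of $X_n$. Weyl's law is due to Selberg for $n=2$, to Miller \cite{Mil01} for $\SL(3,\Z)$, and to M\"uller \cite{Mul} and Lindenstrauss--Venkatesh \cite{LV} for all $n$. Lapid and M\"uller \cite{LM} estimated the remainder. Their work was extended to Hecke operators by Matz and Templier \cite{MT}, and Finis and Lapid \cite{FL} obtained a power saving for Chevalley groups. Brumley and Mili\'cevi\'c \cite{BM} counted cusp forms by analytic conductor. The constants in these results depend on $n$ in an unspecified way, so they do not tell us where the cuspidal spectrum begins when $n$ is large.

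There are non-existence theorems which are uniform in $n$. Normalize the Laplacian so that its spectrum on $L^2(X_n)$ is $[(n^3-n)/24,\infty)$. Miller proved that every cuspidal eigenvalue of $\SL(n,\Z)\bs X_n$ exceeds
\begin{equation}\label{miller}
\frac{n^3-n}{24}+cn
\end{equation}
for an absolute constant $c>0$ (\cite{Mil96}, \cite[Theorem 1.3]{Mil02}). In \cite{Mil02} he asked whether, for fixed $j$, the $j$-th cuspidal eigenvalue has an upper bound of the same shape. A related question, going back to Venkatesh, concerns the growth of the number of cusp forms on $\GL(n)$ with bounded local data as $n\to\infty$. It is discussed in \cite[\S4]{FKM} for function fields and in \cite[\S1]{BM} for number fields. As far as we know, such an upper bound for the first eigenvalue was not available even along a subsequence of $n$.

The purpose of this paper is to answer Miller's question affirmatively, and to show that the number of level one cusp forms with parameters bounded in mean square grows exponentially in $n^2$.

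To state the result, let $\A$ be the ring of adeles of $\Q$. Let $\cC_n$ be the set of unitary cuspidal automorphic representations of $\GL(n,\A)$ with a non-zero vector fixed by $\bK=\mathrm O(n)\prod_p\GL(n,\Z_p)$. Each $\pi\in\cC_n$ has an Archimedean parameter $\lambda_\pi\in\C^n/S_n$, which is imaginary when $\pi_\infty$ is tempered. We call $\pi$ \emph{normalized} if the coordinates of $\lambda_\pi$ add up to $0$. Put
\[
N_n(T)=\#\{\pi\in\cC_n\text{ normalized}:\norm{\lambda_\pi}^2\le nT^2\},
\]
where $\norm\cdot$ is the standard Hermitian norm.

\begin{theo}\label{main}
There are absolute constants $T_0$ and $C$ such that
\[
(T/C)^{n^2/2}\le N_n(T)\le(CT)^{n^2/2}
\]
whenever $T_0\le T\le n$.
\end{theo}

The main case is that of fixed $T$ and $n\to\infty$. The representations which we count have analytic conductor $\prod_i(1+\abs{\lambda_{\pi,i}})\le(1+T)^n$. Thus there are level one cusp forms of bounded root conductor in every rank. Some lower bound on $T$ is necessary, since $N_n(T)=0$ for small $T$ by \eqref{miller}.

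In classical terms, let $E_1(n)\le E_2(n)\le\cdots$ be the cuspidal eigenvalues of the Laplacian on $\GL(n,\Z)\bs X_n$, repeated with multiplicity.

\begin{corollary}\label{cor}
For all $n\ge2$ and $1\le j\le n^{n^2/4}$ we have
\[
E_j(n)-\frac{n^3-n}{24}\asymp n\,j^{4/n^2},
\]
with absolute implied constants. In particular, $\SL(n,\Z)\bs X_n$ has at least $e^{n^2}$ cuspidal eigenvalues below $(n^3-n)/24+Cn$.
\end{corollary}

These results are unconditional. They control the coordinates of $\lambda_\pi$ only in mean square, and they do not give a limiting distribution for the normalized eigenvalues.

The plan of the proof is that of Lapid and M\"uller \cite{LM}. One computes the total spectral mass of a test function geometrically. One then shows that the continuous spectrum carries little of it, by combining upper bounds for the spectrum of the Levi subgroups with information about Rankin--Selberg $L$-functions near $\Re s=1$. Spherical functions of small support cannot isolate bounded parameters when $n$ is large. We therefore apply this plan to a Poincar\'e series supported high in the cusp, so that Arthur's trace formula is replaced by that of Kuznetsov.

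Functions supported high in the cusp were used to produce cusp forms in \cite{LV}, and the Kuznetsov formula for fixed $n$ is studied in \cite{Blo} and \cite{GSW}. Our treatment of exceptional zeros is a variant of the positivity arguments of \cite{HR} and \cite{HT}. Lower bounds for $L$-values through sums of non-negative coefficients appear in \cite{Bru}. Upper bounds for the number of cusp forms through Rankin--Selberg theory, following Venkatesh, appear in \cite[Appendix A]{BTZ}. The main new ingredient is Proposition \ref{mean}, a mean value estimate for Eisenstein series in which the dependence on $n$ is only exponential.

In \S\ref{gl2} we outline the argument for $n=2$. Notation and known results are collected in \S\ref{prelim}. In \S\ref{method} we reduce the theorem to three propositions, which are proved in \S\ref{geom}, \S\ref{spec} and \S\ref{upper}.

\section{The case $n=2$}\label{gl2}

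This section is only a sketch and is not used later. Let $\phi$ be a bump function on $[T,eT]$, where $T>1$, and sum $\phi(\Im z)\cos(2\pi\Re z)$ over $\Gamma_\infty\bs\SL(2,\Z)$. At any point at most one term is non-zero. Hence the resulting Poincar\'e series has Rayleigh quotient $O(T^2)$, and most of its normalized spectral measure lies on eigenvalues $O(T^2)$. In this range the Eisenstein series have mass $O(T^{-1+\epsilon})$, by the lower bound for $\zeta(1+2it)$. A Hecke--Maass form $\pi$ has mass $O(T^{-1}L(1,\pi,\mathrm{Ad})^{-1})=O(T^{-1+\epsilon})$. So there are $\gg T^{1-\epsilon}$ cusp forms with eigenvalue $O(T^2)$. This misses Weyl's law by a factor of about $T$. In rank $n$ the corresponding factor is $T^{n-1}$, which is invisible in Theorem \ref{main}.

Two difficulties arise when $n$ grows. First, the Eisenstein series attached to $\GL(n-1)\times\GL(1)$ should have mass about $T^{-n}$, so in estimating them we cannot lose a factor $C^{n^2}$. Second, Rankin--Selberg $L$-functions may have zeros extremely close to $\Re s=1$, and the known lower bounds for individual $L$-values are far too weak. We will show that such zeros either have little effect or affect too few representations to matter.

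\section{Preliminaries}\label{prelim}

The letter $C$ denotes an absolute constant which may change from line to line. Implied constants are absolute unless we say otherwise. For $x\in\C^k$ we write $\Sigma x=x_1+\dots+x_k$, and $x+s$ is the vector obtained by adding the scalar $s$ to each coordinate. Put $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. We often use $(n/k)^k\le e^n$ and the following consequence of the inequality of arithmetic and geometric means:
\begin{equation}\label{amgm}
\prod_{i,j}(A+\abs{\lambda_i-\lambda_j})\le(A+2R)^{k^2}\qquad(A>0,\ \lambda\in\C^k,\ \norm\lambda^2\le kR^2).
\end{equation}

\subsection{}
Let $G=\GL(k)$, let $U$ be the group of upper unitriangular matrices, and let $\delta$ be the modulus function of the Borel subgroup. Let $\K$ be $\R$ or $\C$, and put $d_\K=[\K:\R]$. Give $U(\K)$ the Lebesgue measure and the character $\psi(u)=\exp(2\pi i\sum_j\Re u_{j,j+1})$. For $x\in\R^k$ let $e^x$ be the diagonal matrix with entries $e^{x_j}$. Let $h_\lambda$ be the function on $G(\K)$ which is right invariant under the standard maximal compact subgroup and satisfies $h_\lambda(ue^x)=\delta^{1/2}(e^x)e^{\langle\lambda,x\rangle}$. With $w_0$ the long Weyl element, put
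\begin{equation}\label{jacquet}
W_\lambda(x)=\prod_{i<j}\Gamma_\R(d_\K+\lambda_i-\lambda_j)\cdot\delta^{-1/2}(e^x)\int_{U(\K)}h_\lambda(w_0ue^x)\overline{\psi(u)}\,du .
\end{equation}
The integral converges for $\Re\lambda_1>\dots>\Re\lambda_k$, and $W_\lambda$ extends to an entire symmetric function of $\lambda$. It grows at most exponentially in $x$, locally uniformly in $\lambda$. We have $\overline{W_\lambda}=W_{\bar\lambda}$ and $W_{\lambda+s}=e^{s\Sigma x}W_\lambda$. Every symmetric polynomial in $\lambda$ is the eigenvalue on $W_\lambda$ of a differential operator with smooth coefficients. In particular,
\begin{equation}\label{toda}
HW_\lambda=-\Bigl(\sum_i\lambda_i^2\Bigr)W_\lambda,\qquad H=-\sum_i\partial_i^2+8\pi^2\sum_{i<k}e^{2(x_i-x_{i+1})}.
\end{equation}

The function $W_\lambda$ is the same for $\K=\R$ and $\K=\C$ \cite{St95}. In our normalization this can be seen as follows. Let $\lambda$ be real and strictly decreasing. In both cases $W_\lambda$ satisfies \eqref{toda}, and $e^{-\langle w_0\lambda,x\rangle}W_\lambda(x)$ is bounded. By the Gindikin--Karpelevich formula, the latter tends to $\prod_{i<j}\Gamma_\R(\lambda_i-\lambda_j)$ when all $x_i-x_{i+1}\to-\infty$. These properties determine $W_\lambda$, by the Feynman--Kac formula (cf.~\cite{BO}).

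Write $\hat\phi(\lambda)=\int_{\R^k}\phi(x)W_\lambda(x)\,dx$. The Whittaker--Plancherel theorem (\cite[Chapter 15]{Wal}, \cite{Koz}) says that $\phi\mapsto\hat\phi$ extends to a unitary map from $L^2(\R^k)$ onto the symmetric functions in $L^2(i\R^k,\omega_k)$, where
\begin{equation}\label{planch}
d\omega_k(\lambda)=\frac1{k!\,(2\pi)^k}\prod_{i<j}\abs{\Gamma_\R(\lambda_i-\lambda_j)}^{-2}\,\abs{d\lambda}.
\end{equation}
We also need Stade's formula \cite{St02}: for $s>\max_i\abs{\Re\lambda_i}+\max_j\abs{\Re\lambda'_j}$,
\begin{equation}\label{stade}
2^k\int_{\R^k}W_\lambda(x)\overline{W_{\lambda'}(x)}\,e^{s\Sigma x-\pi e^{2x_k}}\,dx=\prod_{i,j}\Gamma_\R(s+\lambda_i+\overline{\lambda'_j}).
\end{equation}

\subsection{}
For $\pi\in\cC_k$ and $t\in\R$ we call $\pi_t=\pi\otimes\abs\det^{it}$ a \emph{twist} of $\pi$. Let $\cX_k$ be the set of isobaric sums $\Pi=\pi^1\boxplus\dots\boxplus\pi^r$ with $\pi^i\in\cC_{k_i}$ and $\sum k_i=k$. The $\pi^i$ are the \emph{constituents} of $\Pi$. Let $\lambda_\Pi$ and $\alpha_{\Pi,p}$ be the Archimedean and Satake parameters of $\Pi$, and put $a_\Pi(p^l)=\sum_i\alpha_{\Pi,p,i}^l$. We have $-\overline{\lambda_\Pi}=\lambda_\Pi$ as multisets, and by \cite{JS} and \cite{LRS},
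\begin{equation}\label{lrs}
\abs{\alpha_{\Pi,p,i}}\le p^{1/2},\qquad\abs{\Re\lambda_{\Pi,i}}\le\frac12-\frac1{k^2+1}.
\end{equation}
We write $L(s,\Pi\times\wt\Pi')$ for the finite part of the Rankin--Selberg $L$-function, and $\Lambda=L_\infty L$ with
\[
L_\infty(s,\Pi\times\wt\Pi')=\prod_{i,j}\Gamma_\R(s+\lambda_{\Pi,i}-\lambda_{\Pi',j}).
\]

Let $\mm=(\mm_p)_p$ run over the families of partitions $\mm_{p,1}\ge\dots\ge\mm_{p,k}\ge0$, almost all of them zero. Put $N\mm=\prod_pp^{\Sigma\mm_p}$ and $A_\Pi(\mm)=\prod_ps_{\mm_p}(\alpha_{\Pi,p})$, where $s_{\mm_p}$ is the Schur polynomial. For $\Pi,\Pi'\in\cX_k$, Cauchy's identity gives
\begin{equation}\label{cauchy}
L(s,\Pi\times\wt\Pi')=\sum_\mm A_\Pi(\mm)\overline{A_{\Pi'}(\mm)}\,N\mm^{-s}\qquad(\Re s>1).
\end{equation}

For cuspidal $\pi,\sigma$ we use the following facts (\cite{JS}, \cite{Sha}, \cite{MW89}, \cite{RS}). The Euler product $L(s,\pi\times\wt\sigma)$ converges absolutely for $\Re s>1$, and $\Lambda(s,\pi\times\wt\sigma)=\Lambda(1-s,\wt\pi\times\sigma)$. This function is entire unless $\sigma=\pi_t$, in which case it has simple poles at $it$ and $1+it$. Put $\xi=\Lambda$ in the first case and $\xi=(s-it)(s-1-it)\Lambda$ in the second. Then $\xi$ is entire of order one, its zeros $\rho$ satisfy $0<\Re\rho<1$, and
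\begin{equation}\label{hadamard}
\Re\frac{\xi'}\xi(s,\pi\times\wt\sigma)=\sum_\rho\Re\frac1{s-\rho}.
\end{equation}

\subsection{}
On $G(\A)$ we take the measure $\delta^{-1}(a)\,du\,da\,d\mathbf k$ given by the Iwasawa decomposition. Here $U(\Q)\bs U(\A)$, $\bK$ and each $\Z_p^*$ have volume $1$, and $\R^*$ has the measure $dy/\abs y$. The measure on $G(\A)^1$ is fixed by the Lebesgue measure for $\log\abs\det$. Extend $\psi$ to the standard character of $U(\Q)\bs U(\A)$. Let $a(x,\mm)$ be the diagonal matrix with component $e^x$ at infinity and $(p^{\mm_{p,i}})_i$ at $p$. By \cite{CS}, each $\Pi\in\cX_k$ has a $\bK$-invariant Whittaker function $\cW_\Pi$ with
\[
\cW_\Pi(a)=\delta^{1/2}(a)W_{\lambda_\Pi}(x)A_\Pi(\mm),\qquad a=a(x,\mm).
\]
For $\pi\in\cC_k$ let $f_\pi$ be the cusp form with Whittaker function $\cW_\pi$.

To $g\in G(\A)$ we attach the lattice of row vectors $\mathcal L_g=(\Q^k\cap\hat\Z^kg_{\rm fin}^{-1})g_\infty\subset\R^k$. It depends only on $G(\Q)g$ and has covolume $\abs{\det g}$. For $g\in G(\A)^1$ and $s>1$ let
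\begin{equation}\label{epstein}
E(g,s)=\int_0^\infty\sum_{0\ne v\in\mathcal L_g}e^{-\pi t^{2/k}\norm v^2}\,t^s\,\frac{dt}t=\frac k2\,\Gamma_\R(ks)\sum_{0\ne v\in\mathcal L_g}\norm v^{-ks}.
\end{equation}
For normalized $\pi,\pi'\in\cC_k$, the Rankin--Selberg unfolding together with \eqref{stade} and \eqref{cauchy} gives
\begin{equation}\label{rs}
\int_{G(\Q)\bs G(\A)^1}f_\pi(g)\overline{f_{\pi'}(g)}E(g,s)\,dg=\Lambda(s,\pi\times\wt\pi').
\end{equation}
Since $E(g,s)$ has residue $1$ at $s=1$, we get $\norm{f_\pi}^2=\Res_{s=1}\Lambda(s,\pi\times\wt\pi)$.

For $\Pi\in\cX_k$ with distinct constituents put
\[
L^*(\Pi)=\prod_i\Res_{s=1}L(s,\pi^i\times\wt\pi^i)\prod_{i<j}\abs{L(1,\pi^i\times\wt\pi^j)}^2.
\]
Define a measure $\kappa_k$ on $\cX_k$ by
\begin{equation}\label{kappa}
\int h\,d\kappa_k=\sum_{r\ge1}\frac1{r!}\sum_{(\pi^1,\dots,\pi^r)}\int_{\R^r}\frac{h(\Pi)}{L_\infty(1,\Pi\times\wt\Pi)L^*(\Pi)}\,\frac{dt}{(2\pi)^r},\qquad\Pi=\pi^1_{t_1}\boxplus\dots\boxplus\pi^r_{t_r}.
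\end{equation}
The inner sum is over ordered tuples of normalized cuspidal representations of total rank $k$. The $\Pi$ with a repeated constituent form a null set, which we ignore.

Let $\phi\in L^2(\R^k)$ have compact support and let $c(\mm)$ have finite support. Put $\hat c(\Pi)=\sum_\mm c(\mm)A_\Pi(\mm)$. Define a right $\bK$-invariant function $f$ on $G(\A)$ by
\begin{equation}\label{deff}
f(ua)=\overline{\psi(u)}\,\delta^{1/2}(a)\phi(x)c(\mm),\qquad u\in U(\A),\ a=a(x,\mm),
\end{equation}
and by $f=0$ on the remaining double cosets. Let $\Theta_f(g)=\sum_{\gamma\in U(\Q)\bs G(\Q)}f(\gamma g)$. The spectral side of the Kuznetsov formula is
\begin{equation}\label{kuz}
\int_{G(\Q)\bs G(\A)}\abs{\Theta_f}^2=4^k\int_{\cX_k}\abs{\hat\phi(\lambda_\Pi)\hat c(\Pi)}^2\,d\kappa_k(\Pi).
\end{equation}
This is Parseval's identity for Langlands' spectral decomposition \cite{MW95}. Indeed, the series induced from residual representations are not generic \cite{MW89}, so they do not contribute. The Eisenstein series induced from $f_{\pi^1}\otimes\dots\otimes f_{\pi^r}$ has Whittaker function $\cW_\Pi/\prod_{i<j}\Lambda(1,\pi^i\times\wt\pi^j)$ \cite{Sha}. Finally, $\int_{U(\A)\bs G(\A)}f\,\cW_\Pi=2^k\hat\phi(\lambda_\Pi)\hat c(\Pi)$.

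\section{The counting argument}\label{method}

In the construction below and in \S\S\ref{geom}--\ref{spec} we assume that $T_1\le T\le n$, where $T_1$ is a sufficiently large absolute constant. In particular $n$ is large, and $o(1)$ refers to $n\to\infty$. Fix $\phi_0\in C_c^\infty((0,1))$ of $L^2$-norm $1$ and put
\[
\varphi(x)=\prod_{i=1}^n\phi_0(x_i-(n-i)\log T),\qquad\beta_i=(n-i)\log T+1.
\]
Thus $\varphi$ is supported in the box $\beta_i-1\le x_i\le\beta_i$. We study the measure
\[
d\PP(\Pi)=2^{n-1}\abs{\hat\varphi(\lambda_\Pi)}^2\,d\kappa_n(\Pi)
\]
on $\cX_n$. On the support of $\varphi$ we have $x_n\le1$ and $e^{\Sigma x}\ge T^{n(n-1)/2}$. Hence the Cauchy--Schwarz inequality and \eqref{stade} with $s=1$ give
\begin{equation}\label{atom}
2^{n-1}\abs{\hat\varphi(\lambda_\Pi)}^2\ll T^{-n(n-1)/2}L_\infty(1,\Pi\times\wt\Pi).
\end{equation}

Let $M=\lceil n\log^2n\rceil$ and $J=\lfloor2^n/n^3\rfloor$. By the prime number theorem we can fix disjoint sets $S_1,\dots,S_M$ of primes in $(2^n,2^{n+1}]$, each with $J$ elements. We call $\Pi\in\cX_n$ \emph{typical} if
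\[
\norm{\lambda_\Pi}^2\le n(C_1T)^2\qquad\text{and}\qquad\sum_{p\in S_j}\abs{a_\Pi(p)}^2\ge J/2\quad(1\le j\le M).
\]
The absolute constant $C_1\ge1$ is fixed, before $T_1$, by the following proposition. It is proved in \S\ref{geom}.

\begin{prop}\label{pgeom}
The measure $\PP$ has total mass $1$. If $C_1$ is large enough, the typical $\Pi$ have mass at least $3/4$.
\end{prop}

Put $\eta=n^{-8}$. A pair $(\pi,\sigma)$ of cuspidal representations is \emph{exceptional} if $\sigma$ is not a twist of $\pi$ and $\Lambda(s,\pi\times\wt\sigma)$ has a zero with $\abs{s-1}\le\eta$. We call $\Pi\in\cX_n$ exceptional if $\Pi=\pi\boxplus\sigma$ for such a pair. The next two propositions are proved in \S\ref{spec} and \S\ref{upper}.

\begin{prop}\label{pspec}
\begin{enumerate}
\item The typical $\Pi$ which are neither cuspidal nor exceptional have $\PP$-mass at most $1/8$.
\item If $\Pi$ is typical, and is cuspidal or exceptional, then $L^*(\Pi)\ge\exp(-Cn\log^3n)$.
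\item Let $\pi,\sigma,\tau$ be cuspidal, of rank at most $n$, with parameters of norm $O(n^2)$. If $(\pi,\sigma)$ and $(\pi,\tau)$ are exceptional, then $\tau$ is a twist of $\sigma$.
\end{enumerate}
\end{prop}

\begin{prop}\label{pupper}
For all $k\ge1$ and $R\ge2$ we have $N_k(R)\le(CR)^{k^2/2}(kR)^{Ck}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound follows from Proposition \ref{pupper}, since $T\le n$.

For the lower bound, note that normalizing a cuspidal representation does not increase the norm of its parameter. Also, the variables $t_i$ in \eqref{kappa} satisfy $\abs{t_i}\le n^2$ when $\Pi$ is typical. Consider the twists of one cuspidal representation, or the exceptional $\Pi$ obtained by twisting the two members of one pair. By \eqref{kappa}, \eqref{atom} and Proposition \ref{pspec}(2), the typical $\Pi$ among them have mass at most
\[
w=T^{-n(n-1)/2}\exp(Cn\log^3n).
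\]

An exceptional $\Pi$ has a constituent of rank $k\le n/2$. By Proposition \ref{pspec}(3), the twist class of this constituent determines that of the other. So the typical exceptional $\Pi$ have mass at most
\[
w\sum_{k\le n/2}N_k\bigl(C_1T\sqrt{n/k}\bigr)\le w\,C^{n^2}T^{n^2/8}\le\frac18,
\]
by Proposition \ref{pupper}, provided that $T_1$ is large. By Propositions \ref{pgeom} and \ref{pspec}(1), the typical cuspidal $\Pi$ therefore have mass at least $1/2$. Thus
\[
N_n(C_1T)\ge\frac1{2w}\ge C^{-n^2}T^{n^2/2}.
\]
The theorem follows with $T_0=C_1T_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The $f_\pi$, for normalized $\pi\in\cC_n$, form an orthogonal basis of the cusp forms on $\GL(n,\Z)\bs X_n$. The eigenvalue of $f_\pi$ is $(n^3-n)/24-\frac12\sum_i\lambda_{\pi,i}^2$. By \eqref{lrs},
\begin{equation}\label{energy}
\norm{\lambda_\Pi}^2-\frac n2\le-\sum_i\lambda_{\Pi,i}^2\le\norm{\lambda_\Pi}^2\qquad(\Pi\in\cX_n).
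\end{equation}
For large $n$, the upper bound for $E_j(n)$ follows from Theorem \ref{main} with $T=\max(T_0,Cj^{2/n^2})$. For the lower bound, define $T$ by $nT^2=2E_j(n)-(n^3-n)/12+nT_0^2$. Then $T_0\le T\le n$ and $N_n(T)\ge j$, so $T\gg j^{2/n^2}$. By \eqref{miller}, $E_j(n)-(n^3-n)/24\gg nT^2$. For each of the finitely many remaining $n$ we only need \eqref{miller} and the fact that the cuspidal spectrum is infinite \cite{LV}.
\end{proof}

\section{The geometric side}\label{geom}

We estimate the left-hand side of \eqref{kuz} without Kloosterman sums. Summation over the mirabolic subgroup is an isometry, and the remaining sum runs over short lattice vectors.

\begin{lemma}\label{sieve}
Let $k\ge1$, let $\phi$ be a function on $\R^k$, and let $c(\mm)$ have finite support.
\begin{enumerate}
\item Suppose that $\phi\in C_c^\infty(\R^k)$, and that there is $R>0$ such that $\phi(x)c(\mm)\ne0$ implies
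\[
\mm_{p,k}=0\text{ for all }p,\qquad e^{x_k}\le R<e^{x_i}\prod_pp^{-\mm_{p,i}}\text{ for all }i<k.
\]
Then $\int\abs{\hat\phi(\lambda_\Pi)\hat c(\Pi)}^2\,d\kappa_k=2^{1-k}\norm\phi_2^2\sum_\mm\abs{c(\mm)}^2$.
\item Let $b_1\ge\dots\ge b_k$. Suppose that $\phi$ is supported in $\{x:x_i\le b_i\text{ for all }i\}$ and that $e^{A\norm x}\phi\in L^2$ for all $A$. Then
\[
\int\abs{\hat\phi(\lambda_\Pi)\hat c(\Pi)}^2\,d\kappa_k\le2^ke^{\Sigma b}\sum_\mm\abs{c(\mm)}^2N\mm\int\abs{\hat\phi(\lambda-\tfrac12)}^2\,d\omega_k(\lambda).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The last integral equals $\int\abs\phi^2e^{-\Sigma x}dx$. By truncation and Fatou's lemma we may therefore assume that $\phi$ has compact support in (2) as well. Let $f$ be as in \eqref{deff}. Let $P\subset G$ be the group of matrices with last row $(0,\dots,0,1)$, and put $F(g)=\sum_{\gamma\in U(\Q)\bs P(\Q)}f(\gamma g)$.

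The $\bar\psi$-Whittaker coefficient of $F$ is $f$. Indeed, write $\gamma$ in $\GL(k-1,\Q)$. Integration over the last column of $U$ kills every term for which $\gamma$ is not in the mirabolic subgroup of $\GL(k-1)$, and one continues by induction. Unfolding gives
\begin{equation}\label{isom}
\int_{P(\Q)\bs G(\A)}\abs F^2\abs\det^{-s}=\int_{U(\A)\bs G(\A)}\abs f^2\abs\det^{-s}=2^k\sum_\mm\abs{c(\mm)}^2N\mm^s\int\abs\phi^2e^{-s\Sigma x}dx
\end{equation}
for real $s$. Moreover $\Theta_f(g)=\sum_{0\ne v\in\Q^k}F(\gamma_vg)$, where $\gamma_v\in G(\Q)$ has last row $v$.

Suppose that $F(\gamma_vg)\ne0$. Then some element of $P(\Q)\gamma_vg$ lies in $U(\A)a(x,\mm)\bK$, with $\phi(x)c(\mm)\ne0$. Its last row shows that $vg_\infty$ belongs to $\mathcal L_g$ and has length $e^{x_k}$. Also, $\mathcal L_g$ has a basis whose Gram--Schmidt lengths are, in this order, $l_k,\dots,l_1$, where $l_i=e^{x_i}\prod_pp^{-\mm_{p,i}}$.

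In case (1), $vg_\infty$ is the first vector of this basis, and every lattice vector outside its span is longer than $R$. So the only non-zero terms of $\Theta_f(g)$ are those of $\pm v$, and they are equal. Hence $\int\abs{\Theta_f}^2=2\int\abs F^2$. Now use \eqref{kuz} and \eqref{isom} with $s=0$.

In case (2) we have $l_i\le e^{b_i}$. The number of vectors of $\mathcal L_g$ of length at most $e^{b_k}$ is therefore at most
\[
\prod_i(1+2e^{b_k}/l_i)\le\prod_i(3e^{b_i}/l_i)=3^ke^{\Sigma b}\abs{\det g}^{-1}.
\]
By the Cauchy--Schwarz inequality, $\int\abs{\Theta_f}^2\le3^ke^{\Sigma b}\int\abs F^2\abs\det^{-1}$. Now use \eqref{kuz} and \eqref{isom} with $s=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pgeom}]
Lemma \ref{sieve}(1), with $R=e$ and $\hat c=1$, applies to every smooth function supported in the box $\beta_i-1\le x_i\le\beta_i$. Thus $\PP$ has mass $1$. By polarization and \eqref{toda},
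\[
\int\Bigl(-\sum_i\lambda_{\Pi,i}^2\Bigr)d\PP=\langle H\varphi,\varphi\rangle\ll nT^2.
\]
By \eqref{energy} and Markov's inequality, the set where $\norm{\lambda_\Pi}^2>n(C_1T)^2$ has mass at most $1/8$ for a suitable absolute $C_1$.

Let $p\ne q$ be primes at most $2^{n+1}$. Since $T^{n-2}>e\,4^{n+1}$, the lemma also applies when $\hat c(\Pi)$ is one of
\[
a_\Pi(p),\qquad a_\Pi(p)a_\Pi(q),\qquad a_\Pi(p)^2=s_{(2)}(\alpha_{\Pi,p})+s_{(1,1)}(\alpha_{\Pi,p}).
\]
The mean squares of these functions with respect to $\PP$ are $1$, $1$ and $2$. Hence $\sum_{p\in S_j}\abs{a_\Pi(p)}^2$ has mean $J$ and variance $J$. By Chebyshev's inequality, the set where one of these $M$ sums is less than $J/2$ has mass at most $4M/J\le1/8$.
\end{proof}

\section{The spectral side}\label{spec}

\subsection{}
Let $n=m+k$ with $m,k\ge1$. For $\mu\in\C^m$, $\nu\in\C^k$ and $a\in\{0,1,2\}$ consider the entire function
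\[
G_a^{m,k}(\mu,\nu)=\hat\varphi(\mu,\nu)\prod_{i,j}\Gamma_\R(a+\mu_i-\nu_j)^{-1}.
\]
The case $a=1$ occurs in the contribution of the Eisenstein series, while $a=0$ occurs in the Plancherel measure \eqref{planch}. We need both to be transforms of functions with small support. We reach $a=0$ through $a=2$, which comes from $\GL(n,\C)$.

\begin{lemma}\label{support}
For $a\in\{0,1,2\}$ there is a function $\Phi_a(y,z)$ on $\R^m\times\R^k$, supported in $\{y_i\le\beta_{k+i}\text{ for all }i\}$, such that $e^{A\norm{(y,z)}}\Phi_a\in L^2$ for all $A$ and
\begin{equation}\label{transf}
G_a^{m,k}(\mu,\nu)=\int\Phi_a(y,z)W_\mu(y)W_\nu(z)\,dy\,dz\qquad(\mu\in\C^m,\ \nu\in\C^k).
\end{equation}
\end{lemma}

\begin{proof}
The statement is qualitative, so in this proof constants may depend on $n$ and $T$. Apply the Cauchy--Schwarz inequality and \eqref{stade}, with $s$ large, to the transform of $H^l\varphi$ for large $l$. By \eqref{toda} and Stirling's formula we obtain, for $\Re\lambda$ bounded and every $B$,
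\[
\hat\varphi(\lambda)\ll_B(1+\norm\lambda)^{-B}\exp\Bigl(-\frac\pi4\sum_{i<j}\abs{\Im(\lambda_i-\lambda_j)}\Bigr).
\]
So $s\mapsto G_a^{m,k}(\cdot+s,\cdot)$ is an entire function with values in $L^2(\omega_m\otimes\omega_k)$. Let $\Phi_a\in L^2(\R^m\times\R^k)$ be the inverse transform of its value at $s=0$. The inverse transform of its value at $s$ is $e^{s\Sigma y}\Phi_a$. This is clear for imaginary $s$, and follows for all $s$ by analytic continuation after restricting to compact sets. In particular,
\begin{equation}\label{allS}
e^{s\Sigma y}\Phi_a\in L^2\qquad(s\in\R).
\end{equation}

Next let $a\in\{1,2\}$, and use \eqref{jacquet} for the field $\K$ with $d_\K=a$. For a $k\times m$ matrix $Y$ over $\K$, let $e^{(h'(Y),h''(Y))}$, with $h'\in\R^m$ and $h''\in\R^k$, be the diagonal part of the Iwasawa decomposition of
\[
\begin{pmatrix}0&I_m\\I_k&0\end{pmatrix}\begin{pmatrix}I_k&Y\\0&I_m\end{pmatrix}=\begin{pmatrix}0&I_m\\I_k&Y\end{pmatrix}.
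\]
Its entries are the distances from each row to the span of the rows below it. Therefore
\[
h'_i\le0,\qquad h''_j\ge0,\qquad-\Sigma h'=\Sigma h''=\tfrac12\log\det(I_k+YY^*).
\]
Put $x'=(x_{k+1},\dots,x_n)$ and $x''=(x_1,\dots,x_k)$. We compute \eqref{jacquet} in stages, integrating first over the unipotent subgroup of the Levi factor and then over $Y$, and we conjugate $Y$ by $e^x$. For $\mu,\nu$ in a bounded set and $s$ large this gives
\[
\frac{W_{(\mu+s,\nu)}(x)}{\prod_{i,j}\Gamma_\R(a+s+\mu_i-\nu_j)}=\int\chi(x,Y)\,W_{\mu+s}(x'+h'(Y))\,W_\nu(x''+h''(Y))\,dY.
\]
Here $\chi$ does not depend on $\mu,\nu,s$, and $\abs{\chi(x,Y)}=\delta^{1/2}(e^{(h'(Y),h''(Y))})$. The factor $e^{s\Sigma h'(Y)}$ contained in $W_{\mu+s}$ decays like an arbitrarily large power of $\norm Y$ when $s$ is large. Define
\[
\Phi(y,z)=\int\chi(x,Y)\varphi(x)\,dY,\qquad\text{where }x'=y-h'(Y),\ x''=z-h''(Y).
\]
By Minkowski's inequality, given $A$, the function $e^{s\Sigma y+A\norm{(y,z)}}\Phi$ is in $L^1\cap L^2$ for large $s$. The transform of $e^{s\Sigma y}\Phi$ is then $G_a^{m,k}(\cdot+s,\cdot)$. Hence $\Phi_a=\Phi$, and this function is supported in the set
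\begin{equation}\label{cone}
y_i\le\beta_{k+i},\qquad z_j\ge\beta_j-1,\qquad\Sigma y+\Sigma z\le\Sigma\beta.
\end{equation}

We have $G_0^{m,k}=G_2^{m,k}\prod_{i,j}\frac{\mu_i-\nu_j}{2\pi}$, and this polynomial is symmetric in $\mu$ and in $\nu$. So $\Phi_0$ is obtained from $\Phi_2$ by applying a differential operator, in the sense of distributions. Thus it too is supported in \eqref{cone}.

On the set \eqref{cone} we have $\norm{(y,z)}\le O(1)-2\Sigma y$. So \eqref{allS} gives the asserted decay. Both sides of \eqref{transf} are now entire, and they agree for imaginary $\mu,\nu$.
\end{proof}

\begin{prop}\label{mean}
Let $\mathcal Y\subset\cX_k$ be a measurable set on which $L(1+2\eta,\Pi_2\times\wt\Pi_2)\le B$. Then
\[
\int_{\mathcal Y}\int_{\cX_m}\frac{\abs{\hat\varphi(\lambda_{\Pi_1},\lambda_{\Pi_2})}^2\,d\kappa_m(\Pi_1)\,d\kappa_k(\Pi_2)}{\abs{L_\infty(1,\Pi_1\times\wt\Pi_2)L(1+\eta,\Pi_1\times\wt\Pi_2)}^2}\le C^nB\,T^{-mk}.
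\]
\end{prop}

\begin{proof}
Fix $\Pi_2\in\mathcal Y$ and write $\nu=\lambda_{\Pi_2}$. By the dual Cauchy identity, the part of the Euler product $L(1+\eta,\Pi_1\times\wt\Pi_2)^{-1}$ coming from a finite set of primes $S$ is $\hat c(\Pi_1)$, where $\mm_p=0$ for $p\notin S$ and
\[
c(\mm)=N\mm^{-1-\eta}\prod_{p\in S}(-1)^{\Sigma\mm_p}s_{\mm_p'}(\overline{\alpha_{\Pi_2,p}}).
\]
Here $\mm'_p$ is the conjugate partition, so $c$ has finite support. By \eqref{cauchy},
\[
\sum_\mm\abs{c(\mm)}^2N\mm\le L(1+2\eta,\Pi_2\times\wt\Pi_2)\le B.
\]
Apply Lemma \ref{sieve}(2) to $c$ and the function $y\mapsto\int\Phi_1(y,z)W_\nu(z)\,dz$, and let $S$ exhaust the primes. By Fatou's lemma, the inner integral is at most
\[
2^me^{\beta_{k+1}+\dots+\beta_n}B\int\abs{G_1^{m,k}(\mu-\tfrac12,\nu)}^2\,d\omega_m(\mu).
\]

Now we exchange the two blocks. Since $\mu$ is imaginary and $-\bar\nu=\nu$ as multisets,
\[
\Bigl|\prod_{i,j}\Gamma_\R(\tfrac12+\mu_i-\nu_j)\Bigr|=\Bigl|\prod_{i,j}\Gamma_\R(\tfrac12+\nu_j-\mu_i)\Bigr|.
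\]
As $\hat\varphi$ is symmetric, it follows that
\[
\abs{G_1^{m,k}(\mu-\tfrac12,\nu)}=\abs{G_0^{k,m}(\nu,\mu-\tfrac12)}.
\]
For fixed $\mu$ we integrate the square of the right-hand side over all $\Pi_2\in\cX_k$. We use Lemma \ref{support} with $m$ and $k$ exchanged, and Lemma \ref{sieve}(2) with $\hat c=1$. The double integral in the proposition is then at most
\[
2^nB\,e^{\beta_{k+1}+\dots+\beta_n}e^{\beta_{m+1}+\dots+\beta_n}\iint\abs{G_0^{k,m}(\nu-\tfrac12,\mu-\tfrac12)}^2\,d\omega_k(\nu)\,d\omega_m(\mu).
\]
By \eqref{planch} the last integral equals
\[
\binom nk\int\abs{\hat\varphi(\lambda-\tfrac12)}^2d\omega_n(\lambda)=\binom nk\int\abs\varphi^2e^{-\Sigma x}dx\le2^nT^{-n(n-1)/2}.
\]
Finally, $\binom m2+\binom k2-\binom n2=-mk$.
\end{proof}

\subsection{}
We must now pass from $s=1+\eta$ to $s=1$. In this subsection $\pi,\sigma,\tau$ are cuspidal, of rank at most $n$, with parameters of norm $O(n^2)$. By \eqref{lrs} and Stirling's formula,
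\begin{equation}\label{gamma}
\frac{L_\infty'}{L_\infty}(s,\pi\times\wt\sigma)\ll n^4\qquad(1\le s\le2).
\end{equation}
Let $d(\pi,\sigma)$ be the distance from $1$ to the set of zeros of $\xi(s,\pi\times\wt\sigma)$. Put $\theta(\pi,\sigma)=\abs t$ if $\sigma=\pi_t$, and $\theta(\pi,\sigma)=\infty$ if $\sigma$ is not a twist of $\pi$. Both functions are symmetric.

\begin{lemma}\label{zeros}
\begin{enumerate}
\item The function $\xi(s,\pi\times\wt\sigma)$ has at most one zero in $\abs{s-1}\le\eta$, counted with multiplicity. Its other zeros satisfy $\sum_\rho\Re(s-\rho)^{-1}\ll1/\eta$ for $1\le s\le1+\eta$.
\item If $\sigma$ is a twist of $\pi$ and $d(\pi,\sigma)\le\eta$, then $\theta(\pi,\sigma)\le d(\pi,\sigma)$.
\item If $(\pi,\sigma)$ is exceptional, then $d(\sigma,\sigma)>3\eta$.
\item If $(\pi,\sigma)$ and $(\pi,\tau)$ are exceptional, then $\theta(\sigma,\tau)\le d(\pi,\sigma)+d(\pi,\tau)$.
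\end{enumerate}
\end{lemma}

\begin{proof}
For $0<v\le n^{-6}$ put
\[
\langle\pi,\sigma\rangle=-v\Re\frac{L'}L(1+v,\pi\times\wt\sigma)=v\Re\sum_{p,l}\frac{a_\pi(p^l)\overline{a_\sigma(p^l)}\log p}{p^{l(1+v)}}.
\]
This extends to a positive semi-definite form on formal real linear combinations of representations. By \eqref{hadamard} and \eqref{gamma},
\begin{equation}\label{gram}
\langle\pi,\sigma\rangle=\frac{v^2}{v^2+\theta(\pi,\sigma)^2}-Z(\pi,\sigma)+o(1),\qquad Z(\pi,\sigma)=\sum_\rho\Re\frac v{1+v-\rho}.
\end{equation}
All terms of $Z$ are positive. A zero within $v/2$ of $1$ contributes at least $2/3$, and a zero within $o(v)$ of $1$ contributes $1-o(1)$.

We have $0\le\langle\pi,\pi\rangle\le1+o(1)$, and hence $\abs{\langle\pi,\sigma\rangle}\le1+o(1)$. It follows that $Z(\pi,\sigma)\le2+o(1)$ in all cases. If $\sigma=\pi$, or if $\sigma$ is not a twist of $\pi$, we even get $Z(\pi,\sigma)\le1+o(1)$. In these two cases there is at most one zero within $v/2$ of $1$. When $\sigma=\pi$ such a zero must be real, since the zeros are symmetric under complex conjugation.

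To prove (2), let $\sigma=\pi_t$ and take $v=n^{-7}$. If $\abs t\ge3v$, then by \eqref{gram} the square norm of $\pi_{-t}+\pi+\pi_t$ is at most
\[
3+4\bigl(\tfrac1{10}-1\bigr)+\tfrac2{37}+o(1)<0,
\]
which is impossible. So $\abs t<3n^{-7}$. If $\rho$ is a zero of $\xi(s,\pi\times\wt\sigma)$ within $\eta$ of $1$, then $\rho-it$ is a zero of $\xi(s,\pi\times\wt\pi)$ within $n^{-6}/2$ of $1$. Hence it is unique and real, and $\abs{1-\rho}\ge\abs t$. This proves (2) and the first assertion of (1).

If $\abs{1-\rho}>\eta$ and $1\le s\le1+\eta$, then $\Re(s-\rho)^{-1}\le4\Re(1+\eta-\rho)^{-1}$. So the second assertion of (1) follows from the bound for $Z$ with $v=\eta$.

Take $v=n^{-7}$ again, and let $(\pi,\sigma)$ be exceptional. Then $\langle\pi,\sigma\rangle\le-1+o(1)$. Therefore $\pi+\sigma$ has norm $o(1)$ and $\langle\sigma,\sigma\rangle=1+o(1)$. Thus $Z(\sigma,\sigma)=o(1)$, which gives (3). If $(\pi,\tau)$ is also exceptional, then $\sigma-\tau$ has norm $o(1)$, so $\langle\sigma,\tau\rangle=1+o(1)$. By \eqref{gram}, $\tau=\sigma_t$ with $t=o(v)$. Let $\rho$ and $\rho'$ be the zeros nearest to $1$ for $(\pi,\sigma)$ and $(\pi,\tau)$. Then $\rho$ and $\rho'-it$ are zeros of $\xi(s,\pi\times\wt\sigma)$ within $v/2$ of $1$, so they are equal. This gives (4).
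\end{proof}

Part (4) contains Proposition \ref{pspec}(3). Integrating \eqref{hadamard} over $[1,1+\eta]$ and using part (1) and \eqref{gamma}, we obtain
\begin{equation}\label{residue}
\Res_{s=1}L(s,\pi\times\wt\pi)\asymp\min(\eta,d(\pi,\pi))\,L(1+\eta,\pi\times\wt\pi)
\end{equation}
and, for $\sigma\ne\pi$,
\begin{equation}\label{ratio}
\frac{\abs{L(1,\pi\times\wt\sigma)}}{\abs{L(1+\eta,\pi\times\wt\sigma)}}\asymp Q(\pi,\sigma):=\frac{\min(\eta,d(\pi,\sigma))}{\min(\eta,\theta(\pi,\sigma))}.
\end{equation}
By part (2), $Q(\pi,\sigma)\ge1$ unless the pair is exceptional. The next lemma splits $\Pi$ so that every exceptional zero between the two parts is offset by a nearby pole.

\begin{lemma}\label{split}
Let $\Pi\in\cX_n$ be typical, with distinct constituents, and neither cuspidal nor exceptional. Then $\Pi=\Pi_1\boxplus\Pi_2$, where $\Pi_2$ has rank at most $n/2$ and one or two constituents, and
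\[
\abs{L(1,\Pi_1\times\wt\Pi_2)}\ge C^{-n}\abs{L(1+\eta,\Pi_1\times\wt\Pi_2)}.
\]
\end{lemma}

\begin{proof}
We divide the constituents into blocks. As long as the remaining constituents contain an exceptional pair, we remove one for which $d$ is minimal and make it a block. Each constituent left at the end forms a block by itself. By assumption there are at least two blocks.

Let $(\pi,\sigma)$ be one of the removed pairs, and let $\tau$ be a constituent which remained after its removal. We claim that
\[
Q(\tau,\pi)Q(\tau,\sigma)\ge\tfrac12.
\]
This is clear if neither pair is exceptional. Suppose, say, that $(\pi,\tau)$ is exceptional. By Lemma \ref{zeros}(4) and minimality, $\theta(\sigma,\tau)\le2d(\pi,\tau)\le2\eta$. By Lemma \ref{zeros}(3), $d(\sigma,\tau)\ge d(\sigma,\sigma)-2\eta>\eta$. The product is therefore at least $d(\pi,\tau)/\theta(\sigma,\tau)\ge1/2$.

It follows that for any two distinct blocks, the product of $Q$ over the pairs with one member in each block is at least $1/4$. Let $\Pi_2$ be the sum of the constituents in a block of smallest total rank. There are at most $2n$ pairs with exactly one member in this block, so \eqref{ratio} gives the lemma.
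\end{proof}

\subsection{}
We can now prove the two remaining parts of Proposition \ref{pspec}.

\begin{proof}[Proof of Proposition \ref{pspec}(1)]
For $k\le n/2$ let $\mathcal Y_k$ be the set of $\Pi_2\in\cX_k$ with at most two constituents and $\norm{\lambda_{\Pi_2}}^2\le n(C_1T)^2$. By \eqref{hadamard}, $\abs{\xi(s)}$ increases along $[1,\infty)$. Compare $s=1+2\eta$ with $s=5/2$ for each of the at most four factors of $L(s,\Pi_2\times\wt\Pi_2)$. Writing $\nu=\lambda_{\Pi_2}$ and using \eqref{lrs}, Stirling's formula and \eqref{amgm}, we get
\[
L(1+2\eta,\Pi_2\times\wt\Pi_2)\le\eta^{-4}C^{k^2}\prod_{i,j}(1+\abs{\nu_i-\nu_j})^{3/4}\le C^{nk}T^{3k^2/4}\qquad(\Pi_2\in\mathcal Y_k).
\]

The weight of $\Pi_1\boxplus\Pi_2$ in \eqref{kappa} is the product of the weights of $\Pi_1$ and $\Pi_2$ divided by $\abs{\Lambda(1,\Pi_1\times\wt\Pi_2)}^2$. Moreover, summing over the ways of assigning $j$ of the $r$ constituents to $\Pi_2$ turns $1/r!$ into $1/(j!\,(r-j)!)$. By Lemma \ref{split}, the mass in question is therefore at most $C^n$ times the sum over $k\le n/2$ of the integrals in Proposition \ref{mean}, with $\mathcal Y=\mathcal Y_k$. This is at most
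\[
\sum_{1\le k\le n/2}C^{nk}T^{3k^2/4-(n-k)k}\le\sum_{k\ge1}\bigl(CT^{-1/8}\bigr)^{nk}\le\frac18
\]
if $T_1$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pspec}(2)]
Write $D(s)=L(s,\Pi\times\wt\Pi)=\sum_lb(l)l^{-s}=\prod_pD_p(s)$. By \eqref{cauchy} the coefficients are non-negative and $b(p)=\abs{a_\Pi(p)}^2$. Since $\Pi$ is typical,
\[
\prod_{p\in S_j}D_p(1+\eta)-1\ge\tfrac12J\,2^{-(n+1)(1+\eta)}\gg n^{-3}.
\]
Hence the integers $l$ which have a prime factor in every $S_j$ contribute to $D(1+\eta)$ the amount
\[
D(1+\eta)\prod_{j=1}^M\Bigl(1-\prod_{p\in S_j}D_p(1+\eta)^{-1}\Bigr)\ge\epsilon D(1+\eta),\qquad\epsilon=\exp(-Cn\log^3n).
\]
All these integers exceed $X=2^{nM}$. Therefore
\begin{equation}\label{tail}
\frac\epsilon2D(1+\eta)\le\sum_l\frac{b(l)}{l^{1+\eta}}(1-e^{-l/X})=\frac{-1}{2\pi i}\int_{\Re z=-\eta/2}D(1+\eta+z)\Gamma(z)X^z\,dz.
\end{equation}

Let $r\in\{1,2\}$ be the number of constituents. The function $g(s)=(s-1)^rD(s)$ is entire of finite order, and $g(1)=L^*(\Pi)$. We have
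\[
\abs{g(s)}\le\bigl(n(2+\abs{\Im s})\bigr)^{Cn^2}\qquad(-2\le\Re s\le3).
\]
This holds on $\Re s=3$ by \eqref{lrs}, on $\Re s=-2$ by the functional equation, and in between by the Phragm\'en--Lindel\"of principle. Move the contour in \eqref{tail} to $\Re z=-1/2$. The new integral is at most $n^{Cn^2}X^{-1/2}\le\epsilon/4$. Since $D(1+\eta)\ge1$, the residue $\mathcal R$ of the integrand at $z=-\eta$ satisfies
\begin{equation}\label{resbig}
\abs{\mathcal R}\ge\tfrac14\epsilon D(1+\eta).
\end{equation}

If $\Pi$ is cuspidal, then $\mathcal R\ll g(1)/\eta$. So $L^*(\Pi)\gg\epsilon\eta$.

Let $\Pi=\pi\boxplus\sigma$ be exceptional, and put $d=d(\pi,\sigma)\le\eta$. By \eqref{residue}, \eqref{ratio} and Lemma \ref{zeros}(3), we have $g(1)\asymp d^2D(1+\eta)$. The real number $g'(1)/g(1)$ is $O(1/d)$, by \eqref{hadamard}, \eqref{gamma} and Lemma \ref{zeros}(1),(3). Thus
\[
\mathcal R\ll\frac{g(1)}\eta\Bigl(\frac1d+\frac1\eta+\log X\Bigr)\ll\frac d\eta D(1+\eta).
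\]
Now \eqref{resbig} gives $d\gg\epsilon\eta$, and so $L^*(\Pi)\gg(\epsilon\eta)^2$.
\end{proof}

\section{The upper bound}\label{upper}

It remains to prove Proposition \ref{pupper}. We attach to the cusp forms a system of vectors which is quantitatively independent, but lies close to a space of known dimension. Throughout, $\pi\in\cC_k$ is normalized and $\norm{\lambda_\pi}^2\le kR^2$. We abbreviate $\Lambda(s,\pi\times\wt\pi)$ to $\Lambda(s)$, and similarly for $L$ and $L_\infty$. Let $A$ be the least odd integer with $A-4\ge\max(1,\log R)$.

First we bound $\norm{f_\pi}$ from below. A lattice of rank $k$ with minimum $l$ has at most $(3t)^k$ vectors of length at most $tl$, for $t\ge1$. Hence $\sum_{v\ne0}\norm v^{-3k}\le2\cdot3^kl^{-3k}$. Since $\Gamma_\R(3k)^2\le\Gamma_\R(6k)$, it follows from \eqref{epstein} that $E(g,3)^2\le C^kE(g,6)$. By \eqref{rs} and the Cauchy--Schwarz inequality,
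\[
\Lambda(3)^2\le C^k\norm{f_\pi}^2\Lambda(6).
\]
We have $1\le L(s)\le C^{k^2}$ for $s\ge3$. By Stirling's formula and \eqref{amgm}, $L_\infty(s)\le(CR)^{(s-3)k^2/2}L_\infty(3)$ for $s=6$ and $s=A$. Consequently,
\begin{equation}\label{normlow}
\norm{f_\pi}^2\ge(CR)^{-Ak^2/2}L_\infty(A).
\end{equation}

Next put
\[
w_\lambda(x)=2^{k/2}W_\lambda(x)\exp\bigl(\tfrac12(A\Sigma x-\pi e^{2x_k})\bigr),\qquad v_\pi=w_{\lambda_\pi}\otimes\bigl(A_\pi(\mm)N\mm^{-A/2}\bigr)_\mm\in L^2(\R^k)\otimes\ell^2.
\]
By \eqref{stade} and \eqref{cauchy}, $\langle v_\pi,v_{\pi'}\rangle=\Lambda(A,\pi\times\wt\pi')$. By Poisson summation the sum under the integral in \eqref{epstein} is at least $t^{-1}-1$. Integrating over $0<t<1$ gives $E(g,A)\ge A^{-2}$. So \eqref{rs} and the orthogonality of the $f_\pi$ yield
\begin{equation}\label{indep}
\Bigl\|\sum_\pi c_\pi v_\pi\Bigr\|^2\ge A^{-2}\sum_\pi\abs{c_\pi}^2\norm{f_\pi}^2.
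\end{equation}

Cover the possible parameters by $(kR)^{Ck}$ balls of radius $(kR)^{-3}$, each centered at one of them. Fix one ball, with center $\lambda_0$. On the concentric ball of twice the radius, $\lambda\mapsto w_\lambda$ is holomorphic and $\norm{w_\lambda}\asymp\norm{w_{\lambda_0}}$, by \eqref{stade} and Stirling's formula. Let
\[
X=(C_2R)^{k^2/2},\qquad q=\lceil A\log_2X\rceil,
\]
where $C_2$ is a large constant to be chosen. Let $V_1$ be the span of the Taylor coefficients of $w_\lambda$ at $\lambda_0$ of degree at most $q$. Let $V_2$ be the space of sequences supported on $N\mm\le X$. Since $\sum_\mm N\mm^{-s}=\prod_{j\le k}\zeta(js)$, we have $\dim V_2\le X\prod_{j\ge2}\zeta(j)\le3X$. So $V=V_1\otimes V_2$ has dimension at most $3X(q+1)^k$.

If $\lambda_\pi$ lies in our ball, Cauchy's estimates and \eqref{cauchy} give
\[
\operatorname{dist}(v_\pi,V)^2\ll\norm{w_{\lambda_0}}^2\bigl(4^{-q}L(A)+X^{3-A}L(3)\bigr)\le C^{k^2}X^{3-A}\norm{w_{\lambda_0}}^2.
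\]
Suppose that there are $1+\dim V$ such $\pi$. Some combination $\sum c_\pi v_\pi$ of them with $\sum\abs{c_\pi}^2=1$ is then orthogonal to $V$. Its square norm is at most $\sum_\pi\operatorname{dist}(v_\pi,V)^2$. By \eqref{normlow} and \eqref{indep},
\[
(CR)^{-Ak^2/2}\le C^{k^2}(q+1)^kX^{4-A}.
\]
We have $q\ll k^2R\log C_2$. Raising the inequality to the power $2/k^2$ therefore gives
\[
(C_2/C)^{A-4}\ll R^6(\log C_2)^2,
\]
with constants independent of $C_2$. As $A-4\ge\max(1,\log R)$, this is false for a sufficiently large absolute $C_2$. Hence each ball contains the parameters of at most $3X(q+1)^k$ representations. Summing over the balls proves Proposition \ref{pupper}, and completes the proof of Theorem \ref{main}. \qed

\end{document}
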